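\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin={28mm,28mm},vmargin={30mm,35mm}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ug}{\boldsymbol{u}}
\newcommand{\vg}{\boldsymbol{v}}
\newcommand{\wg}{\boldsymbol{w}}
\newcommand{\eg}{\mathbf{e}}
\newcommand{\xg}{\mathbf{x}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pa}[2]{\langle #1,#2\rangle_A}

\title[Non-uniqueness and chaos in a fluid--structure system]{Non-uniqueness and chaos for a fluid--structure system with small periodic source terms}
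\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 2D Navier--Stokes equations in a channel whose upper wall is a clamped, damped Euler--Bernoulli beam, with time-periodic inflow and outflow data. Casanova proved that small data produce a periodic strong solution and left its uniqueness open. We show that uniqueness fails for all values of the physical parameters, for every period, and for arbitrarily small data. Moreover, arbitrarily small smooth data of long period can produce any number of periodic solutions, subharmonics of all orders, and chaotic solutions. All these solutions are strong and free of contact, but the channel is nearly closed at one point. They are obtained by reducing the full system, near a collapsed state, to a planar differential equation. Uniqueness for small data is restored by a lower bound on the gap and an upper bound on the energy.
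\end{abstract}
\maketitle

\section{Introduction}

A viscous fluid confined by rigid walls responds to a weak periodic forcing with exactly one periodic motion, by the classical energy method \cite{Se}. This paper asks what remains of that principle when one wall is elastic. We work with the model of blood flow for which Casanova \cite{Ca} constructed time-periodic strong solutions under small source terms, leaving their uniqueness as an open question. We show that uniqueness fails however small the source terms are, and that small source terms can even generate chaotic motions.

Let $L>0$. The beam is the graph of a function $h(\cdot,t)>0$ and the fluid fills
\[
\Omega_{h}=\{(x,y)\mid 0<x<L,\ 0<y<h(x,t)\}.
\]
The fixed parts of the boundary are $\Gamma_i=\{0\}\times(0,1)$, $\Gamma_o=\{L\}\times(0,1)$ and $\Gamma_b=(0,L)\times\{0\}$. With $A=\alpha\partial_x^4-\beta\partial_x^2$ and $\sigma(\ug,p)=-pI+\nu(\nabla\ug+\nabla\ug^T)$, the system is
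\begin{equation}\label{sys}
\begin{aligned}
&\ug_t+(\ug\cdot\nabla)\ug-\operatorname{div}\sigma(\ug,p)=0,\quad \operatorname{div}\ug=0\ \text{ in }\Omega_{h},\\
&\ug=h_t\eg_2\ \text{ on }\{y=h\},\qquad \ug=0\ \text{ on }\Gamma_b,\\
&\ug=6y(1-y)F(t)\,\eg_1\ \text{ on }\Gamma_i,\\
&u_2=0\ \text{ and }\ p+\tfrac12|\ug|^2=G(t)\ \text{ on }\Gamma_o,\\
&h_{tt}-\gamma h_{txx}+Ah=-\eg_2\cdot\sigma(\ug,p)_{|y=h}(-h_x,1)^T\ \text{ on }(0,L),\\
&h=1\ \text{ and }\ h_x=0\ \text{ at }x=0,L.
\end{aligned}
\end{equation}
The constants $L,\nu,\alpha,\gamma>0$ and $\beta\ge0$ are arbitrary and fixed throughout. This is system (1.1) of \cite{Ca}, with displacement $\eta=h-1$, a parabolic inflow of rate $F$, and a uniform outlet pressure $G$. Put $\Omega=(0,L)\times(0,1)$. We call a solution defined for all $t\in\R$ \emph{regular} if $\inf h>0$ and, after the change of variable $z=y/h$,
\[
(\ug,p,h)\in C_b^\infty\big(\R;\boldsymbol H^2(\Omega)\times H^1(\Omega)\times H^4(0,L)\big),
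\]
where $C^\infty_b$ means that all time derivatives are bounded. A periodic regular solution is a strict solution in the class of \cite[Theorem 1]{Ca}.

Under various conditions at the ends of the channel, the initial value problem has local strong solutions \cite{BdV,Le,Ca2}. In a horizontally periodic channel the beam does not reach the bottom and strong solutions are global; this is due to Grandmont and Hillairet \cite{GH} for $\gamma>0$ and to Liu \cite{Liu} for $\gamma=0$. After \cite{Ca}, time-periodic solutions were found for plates and shells \cite{MS1,MS2}, for nonlinear plates \cite{Mi} and for multilayered walls \cite{BMR}. These are existence results for small forcing, near the configuration at rest.

Our solutions lie near a different configuration. A negative pressure in the left part of the channel can hold the beam against the bottom at one point, while the outlet pressure is zero. This \emph{sealed state} is formally an equilibrium with $F=G=0$. If the gap is opened to a height of order $\delta^2$, the leak through it is of order $\delta^5$, so very small data control the motion. Section \ref{sec:red} proves that, on the time scale $\delta^{-3}$, this motion obeys a planar differential equation for the gap and the volume of the left pocket. In Section \ref{sec:per} we find a nondegenerate equilibrium and a horseshoe for this equation, and transfer them to Galerkin approximations of \eqref{sys} by fixed point arguments. The appendix supplies the limit in the Galerkin parameter and the regularity. The results are as follows.

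\begin{theorem}\label{th:two}
Let $T>0$ and let $\widetilde Q$ be a smooth $T$-periodic function with mean value $Q<0$. For every sufficiently small $\eps>0$, system \eqref{sys} with $F=\eps\widetilde Q$ and $G=0$ has a $T$-periodic regular solution such that
\[
\min_x h(x,t)=(C_*|Q|\eps)^{2/5}(1+o(1))\quad\text{as }\eps\to0,
\]
uniformly in $t$, where $C_*>0$ depends only on $L,\nu,\alpha,\beta$. The solution given by \cite[Theorem 1]{Ca} has a height bounded below independently of $\eps$. Hence the $T$-periodic strict solution is not unique.
\end{theorem}

\begin{theorem}\label{th:chaos}
Let $R>0$, $k\in\mathbb N$ and $n\ge2$. For every sufficiently large $T$ there are smooth $T$-periodic data with
\[
\|F\|_{C^k(\R)}+\|G\|_{C^k(\R)}\le R,
\]
and disjoint compact intervals $I_1,\dots,I_n\subset(0,\infty)$, with the following property. For every sequence $(i_j)\in\{1,\dots,n\}^{\mathbb Z}$, system \eqref{sys} has a regular solution such that
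\[
\min_x h(x,jT)\in I_{i_j}\quad\text{for all }j\in\mathbb Z.
\]
If the sequence is $l$-periodic, the solution can be chosen $lT$-periodic. In particular there are at least $n^l$ solutions of period $lT$, for every $l\geq1$. All these solutions belong to a compact family on which translation by $T$ has topological entropy at least $\log n$.
\end{theorem}

At bounded energy, near-collapse is the only way in which uniqueness for small data can fail.

\begin{theorem}\label{th:uniq}
For every $M\geq1$ there is $R>0$ such that, if $F,G\in C_b^\infty(\R)$ and $\|F\|_{C^3}+\|G\|_{C^3}\le R$, then \eqref{sys} has at most one regular solution satisfying
\begin{equation}\label{bound}
h\ge 1/M,\qquad \|h\|_{H^2}+\|h_t\|_{L^2}+\|\ug\|_{L^2(\Omega_h)}\le M\qquad\text{for all }t\in\R.
\end{equation}
\end{theorem}

It is essential in Theorems \ref{th:two} and \ref{th:chaos} that the flow rate, and not the pressure, is prescribed on $\Gamma_i$: the inlet pressure of our solutions is not small. We make no claim about their stability.

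Multiple steady states and irregular oscillations of collapsible tubes and channels are well documented by experiments, computations and formal asymptotics, mostly at large Reynolds number \cite{BRP,GJ,WLS}. On the rigorous side, Hopf bifurcation for a spring-mounted body is established under spectral hypotheses in \cite{BGG}, and a computer-assisted proof of chaos for the 2D Navier--Stokes equations is given in \cite{NSC}. We know of no earlier proof of chaos for the Navier--Stokes equations coupled to an elastic wall. The mechanism found here is viscous and uses no inertia.

Several tools come from earlier work. Narrow necks between regions of constant pressure are familiar in formal lubrication theory \cite{JW}. The test fields $\vg_Y$ below and the identity for $\frac{d}{dt}\int h^{-1}$ are those of \cite{GH}. The time-differentiated estimate of the appendix is in the spirit of \cite{SS}. Section \ref{sec:chaos} uses fast controls as in geometric control theory \cite{AS}, steep H\'enon-type maps as in \cite{AA}, and a topological horseshoe argument as in \cite{Zg}.

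\subsection{The system in a reference configuration}
Let $\chi(z)=3z^2-2z^3$. To a function $\Psi$ on $\Omega$ we associate the divergence-free field
\[
\ug_h[\Psi]=(\partial_y,-\partial_x)\big[\Psi(x,y/h)\big]=\big(\Psi_z/h,\ -\Psi_x+zh_x\Psi_z/h\big).
\]
Let $W$ be the space of $\Theta\in H^2(\Omega)$ such that $\Theta$ and $\nabla\Theta$ vanish on $\{z=0\}$, $\{z=1\}$ and $\{x=0\}$, and $\Theta_x=0$ on $\{x=L\}$. Set
\[
\cV=\{Y(x)\chi(z)+\Theta\mid Y\in H^2(0,L),\ Y'\in H^1_0(0,L),\ \Theta\in W\},\qquad \cT(Y\chi+\Theta)=-Y',
\]
and let $\cV_0$ be the subspace where $Y(0)=0$. For $f\in H^1(\Omega)$ we have
\begin{equation}\label{prod}
\|h_{xx}f\|_{L^2(\Omega)}\le\|h_{xx}\|_{L^2}\sup_x\|f(x,\cdot)\|_{L^2(0,1)}\le C\|h_{xx}\|_{L^2}\|f\|_{H^1(\Omega)}.
\end{equation}
Consequently, if $h\in1+H^2_0$ is positive, $\Psi\mapsto\ug_h[\Psi]$ identifies $\cV$ with the divergence-free $H^1$ fields that vanish on $\Gamma_b$, are multiples of $y(1-y)\eg_1$ on $\Gamma_i$, are horizontal on $\Gamma_o$, and equal $\varphi\eg_2$ on the beam for some $\varphi\in H^1_0$. Here $\varphi=\cT\Psi$, and $Y(x)$ is the flux through the vertical section at $x$. We write $\vg_Y=\ug_h[Y\chi]$.

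The velocity in \eqref{sys} is $\ug=\ug_h[\Psi]$, where
\[
\Psi=q\chi+\Theta,\qquad q=F-\int_0^xh_t .
\]
Since $u_1=0$ on the beam, $\eg_2\cdot\nabla\ug^T(-h_x,1)^T=\operatorname{div}\ug=0$ there. Also $\partial_xu_1=0$ on $\Gamma_o$. With $\pa fg=\int_0^L(\alpha f''g''+\beta f'g')$, the weak form of \eqref{sys} is therefore
\begin{multline}\label{weak}
\int_{\Omega_h}\big((\ug_t+\ug\cdot\nabla\ug)\cdot\vg+\nu\nabla\ug:\nabla\vg\big)-\frac12\int_{\Gamma_o}|\ug|^2v_1\\
+\int_0^L(h_{tt}\varphi+\gamma h_{tx}\varphi_x)+\pa{h-1}{\varphi}+G\,Y(L)=0
\end{multline}
for all $\Phi=Y\chi+\Theta'\in\cV_0$ with $\varphi=\cT\Phi\in H^2_0$, where $\vg=\ug_h[\Phi]$.

\subsection{Function spaces and Galerkin approximation}
An unmarked norm $\|\cdot\|$ is an $L^2$ norm, and $\|f\|_A^2=\pa ff$. Let $E_N$ be spanned by the first $N$ clamped eigenfunctions of $A$. The projection $\Pi_N$ onto $E_N$ is orthogonal both in $L^2$ and for $\pa\cdot\cdot$. Let $W_N\subset W$ be increasing finite-dimensional spaces with dense union, and let $\cV_N\subset\cV_0$ consist of the $Y\chi+\Theta$ with $Y'\in E_N$ and $\Theta\in W_N$. A \emph{Galerkin solution} has $h\in1+E_N$, $h>0$, $\Theta\in W_N$, and satisfies \eqref{weak} for all $\Phi\in\cV_N$. The mass matrix is positive definite, so this is a smooth ordinary differential equation for $(h,h_t,\Theta)$. The dissipation is
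\[
D=\nu\|\nabla\ug\|^2+\gamma\|h_{tx}\|^2 .
\]

We shall need the energy relative to a given profile $S^\circ(t)\in1+E_N$. Put
\[
\bar Y=F-\int_0^xS^\circ_t,\qquad \wg=\ug-\vg_{\bar Y},\qquad g=h-S^\circ,\qquad \cE=\tfrac12\big(\|\wg\|^2+\|g_t\|^2+\|g\|_A^2\big).
\]
The field $\wg$ is admissible in \eqref{weak}, with flux $Y=q-\bar Y$ and $\varphi=g_t=-Y'$. The transport formula gives
\begin{multline}\label{energy}
\frac{d\cE}{dt}+\nu\int\nabla\ug:\nabla\wg+\gamma\int h_{tx}g_{tx}=\pa{S^\circ-1}{Y'}-G\,Y(L)\\
-\int(\partial_t\vg_{\bar Y}+\ug\cdot\nabla\vg_{\bar Y})\cdot\wg-\int S^\circ_{tt}g_t+\frac12\int_{\Gamma_o}u_1w_1(\vg_{\bar Y})_1 .
\end{multline}

\section{Reduced system}\label{sec:red}

\subsection{Sealed states}
\begin{lemma}\label{lem:seal}
For each $s\in(0,L)$ there are unique $S\in1+H^2_0$ and $G_*,P\in\R$ such that
\begin{equation}\label{seal}
AS=G_*+P\one_{(0,s)},\qquad S(s)=S'(s)=0 .
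\end{equation}
Let $\kappa=S''(s)$. Let $\phi\in H^2_0$ be the unique function with $\int_0^s\phi=0$ and $\phi(s)=\kappa$ for which there are numbers $B_1,B_2$ with
\begin{equation}\label{phi}
\pa{\phi}{f}=-Pf'(s)-B_1\int_0^sf+B_2f(s)\qquad\text{for all }f\in H^2_0 .
\end{equation}
There is a compact interval $J\subset(0,L)$, with an interior point $s_0$, such that $G_*(s_0)=0$ and, uniformly for $s\in J$,
\[
P<0,\qquad \kappa>0,\qquad S(x)\asymp(x-s)^2,\qquad B_1\ne0 .
\]
\end{lemma}

The function $\phi$ exists by the Lax--Milgram lemma. On each side of $s$, both $S$ and $\phi$ solve linear equations with constant coefficients, and they are determined by uniquely solvable matching conditions. Hence $G_*,P,\kappa,B_1,B_2$ are smooth in $s$. The functions $S$ and $\phi$ are smooth in $(x,s)$ up to the diagonal from either side. Across the diagonal, $S$ is $C^3$ in $(x,s)$ and $\phi$ is $C^1$ in $x$.

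\begin{proof}
If $v=f'$, then $-\alpha v''+\beta v=g$ with $g'=-Af$. We use the maximum principle for this equation, in particular in the following form.

\smallskip
$(*)$ \emph{If $v$ vanishes at both ends of an interval and has a strict sign inside, then $g$ takes that sign somewhere inside.}
\smallskip

\emph{Step 1.} For $0<s\le L$ let $w_s\in H^2_0$ solve $Aw_s=\one_{(0,s)}$. Then $v=w_s'$ vanishes at $0$ and $L$ and has zero mean, and $g=c-\min(x,s)$ for some constant $c$. Since $v$ changes sign, so does $g$, and $0<c<s$. Let $z$ be an interior zero of $v$. Hopf's lemma, on $(0,z)$ if $z\le c$ and on $(z,L)$ if $z\geq c$, gives $v'(z)<0$. So there is exactly one such zero, and $w_s$ is positive with a unique, nondegenerate maximum. Moreover $w_s''(0)>0$, since $v'(0)=0$ would give $v''(0)<0$ and $v<0$ near $0$. Likewise $w_s''(L)>0$. For $s=L$, symmetry gives $z=c=L/2$, whence $w_L'''(0)<0<w_L'''(L)$.

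\emph{Step 2.} Writing $S=1+G_*w_L+Pw_s$ turns \eqref{seal} into two linear equations for $(G_*,P)$. Let $f=G_*w_L+Pw_s$ satisfy $f(s)=f'(s)=0$. Then $f$ is clamped on $(0,s)$ and on $(s,L)$, with constant loads $G_*+P$ and $G_*$. Apply the end of Step 1 on each of these intervals. Continuity of $f''$ at $s$ forces the two loads to have the same sign, and continuity of $f'''$ forces opposite signs. Both loads therefore vanish, and \eqref{seal} is uniquely solvable.

\emph{Step 3.} We have $w_s'(s)<0$ for $s$ near $L$, since the maximum point is then near $L/2$. For small $s$, let $w^0$ solve $Aw^0=\one_{(0,s)}$ and vanish on $(s,L)$. Then $w^0(0)=O(s^4)$ and $(w^0)'(0)=-s^3/(6\alpha)+O(s^5)$. The difference $w_s-w^0$ solves the homogeneous equation, so it is $O(s^3)$ in $C^2$, and $w_s'(s)=s^3/(6\alpha)+O(s^4)>0$. Thus $w_{s_0}'(s_0)=0$ for some $s_0$. For $s=s_0$ we get $S=1-w_{s_0}/w_{s_0}(s_0)$ and $G_*=0$. By Step 1, $P<0$, $\kappa>0$, $S\asymp(x-s_0)^2$, and $S''<0$ at $0$ and $L$.

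\emph{Step 4.} Suppose that $B_1=0$ at $s=s_0$. Choose $f\in H^2_0\setminus\{0\}$ with $f(s)=0$ and $Af=c\one_{(0,s)}+c'\delta_{x=s}$ for some $c,c'$. Then \eqref{phi} gives $c'\kappa=-Pf'(s)$. If $f'(s)=0$, then $c'=0$ and $f=0$ by Step 2. So we may normalize $f'(s)=-\kappa$, and then $c'=P$.

The function $f+S'$ vanishes at $0,s,L$ and solves $A(f+S')=c\one_{(0,s)}$. Its derivative $v$ has zero mean on $(0,s)$ and on $(s,L)$, and $v(s)=0$, $v(0)<0$, $v(L)<0$. The corresponding $g$ is continuous, affine on $(0,s)$ and constant on $(s,L)$. On $(s,L)$ the function $v$ is positive somewhere, so $g>0$ there by $(*)$. If $v'(s)\le0$, then $v''(s)<0$ makes $v$ negative just to the right of $s$, which contradicts $(*)$. Hence $v'(s)>0$. So $v$ has a negative nodal interval ending at $s$, and a positive one further left. By $(*)$, $g$ takes the signs $+,-,+$ at three increasing points of $(0,s]$. This is impossible for an affine function.

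All the strict inequalities persist for $s$ near $s_0$.
\end{proof}

For $\beta=0$ a direct computation gives $s_0=(1-1/\sqrt3)L$.

\subsection{The planar equation}
A \emph{control} is a pair of smooth functions $s:[0,\tau_*]\to J$ and $Q:[0,\tau_*]\to\R$. For small $\delta>0$ we use the slow time $\tau=\delta^3t$, and a dot denotes $d/d\tau$. From now on $S,P,\kappa,\phi$ correspond to $s=s(\tau)$. We choose the data
\begin{equation}\label{data}
G=G_*(s),\qquad F=\frac{d}{dt}\int_0^{s}S\,dx+\delta^5Q_\delta(t)=\delta^3\int_0^sS_\tau\,dx+\delta^5Q_\delta(t).
\end{equation}
Two cases are allowed. Either $Q_\delta(t)=Q(\delta^3t)$, or $Q$ is constant and $Q_\delta=\widetilde Q$ is a fixed smooth periodic function of $t$ with mean $Q$. In both cases $Q_\delta$ and $dQ_\delta/dt$ are uniformly bounded, and $Q_\delta\rightharpoonup Q$ as functions of $\tau$.

Define smooth functions of $s\in J$ by
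\[
B_3=\tfrac12\big(\phi'(s)-S'''(s)\big),\qquad \varrho=\exp\int_{s_0}^s\frac{4B_3}{3\kappa},\qquad r=\pi\varrho\sqrt{2/\kappa}.
\]
For a Galerkin solution we write $h=S+\delta^2\zeta$ and set
\[
V=\int_0^s\zeta,\qquad m=\zeta(s),\qquad \xi=r\,m^{-1/2},\qquad \xg=(V,\xi),\qquad
\cN=\|\zeta\|_{H^2}+\delta^{-2}(\|\ug\|+\|h_t\|).
\]
The reduced system, on the half-plane $\mathcal P=\R\times(0,\infty)$, is
\begin{equation}\label{ode}
\dot V=Q-a_1(s)\xi^{-5}+a_2(s)\dot s\,\xi^{-2},\qquad \dot\xi=-a_3(s)V+a_4(s)\xi^{-2},
\end{equation}
where
\[
a_1=\frac{P\sqrt{2\kappa}\,r^5}{9\pi\nu}<0,\qquad a_2=\frac43r^2>0,\qquad a_3=\frac{\varrho B_1}{6\nu}\ne0,\qquad a_4=\frac{\varrho r^2}{6\nu}\Big(B_2-\frac{2PB_3}{3\kappa}\Big).
\]
The term with $a_1$ is the leak through the gap. The term with $a_2$ is the peristaltic pumping caused by moving the gap. Let $\cR^\tau$ be the flow of \eqref{ode} from time $0$ to time $\tau$.

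\begin{theorem}\label{th:red}
Fix a control and a compact set $K\subset\mathcal P$ on which $\cR^\tau$ is defined for $0\le\tau\le\tau_*$. There is $C_0$ with the following property. Given $M,\eps>0$, if $\delta$ is small enough and $N\ge N(\delta)$, then every Galerkin solution with data \eqref{data}, $\xg(0)\in K$ and $\cN(0)\le M$ exists for $0\le\tau\le\tau_*$ and satisfies
\begin{gather*}
|\xg(\tau)-\cR^\tau\xg(0)|\le\eps,\qquad \cN(\tau)\le C_0\big(1+Me^{-\tau/(C_0\delta^2)}\big),\qquad \int_0^{\tau_*}D\,d\tau\le C_0\delta^5,\\
\min_xh=\delta^2\big(m+O(\delta^{1/2})\big).
\end{gather*}
\end{theorem}

The rest of this section proves Theorem \ref{th:red}. Let $\mathcal K\subset\mathcal P$ be a compact neighbourhood of the orbits of \eqref{ode} issued from $K$. We work on the maximal interval $[0,\tau_\delta]\subset[0,\tau_*]$ on which
\begin{equation}\label{boot}
\xg\in\mathcal K,\qquad \cN\le\delta^{-1/2}.
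\end{equation}
In Sections \ref{sec:lub} and \ref{sec:en}, the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\delta$, $N$ or $M$.

\subsection{Reynolds equation with remainder}\label{sec:lub}
Let $d=(\delta^2+(x-s)^2)^{1/2}$. By \eqref{boot}, $|h-S-\delta^2m|\lesssim\delta^{3/2}|x-s|\le\delta^{1/2}d^2$. Hence
\begin{equation}\label{geom}
h\asymp d^2,\qquad |h_x|\lesssim d,\qquad \|h_{xx}-S_{xx}\|\lesssim\delta^{3/2},\qquad \min_x h=\delta^2\big(m+O(\delta^{1/2})\big).
\end{equation}
We measure fluxes by
\[
|Y|_\delta^2=\int_0^L\Big(\frac{Y^2}{d^6}+\frac{Y'^2}{d^2}+Y''^2\Big).
\]
For $j=0,1,2$, if $Y$ vanishes to order $j$ at $s$, then
\begin{equation}\label{order}
|Y|_\delta\lesssim\delta^{j-5/2}\|Y\|_{H^3}.
\end{equation}

Poincar\'e's inequality on vertical segments bounds $\|\ug/h\|^2$, $\int q^2/h^3$ and $\int h_t^2/h$ by $C\|\partial_y\ug\|^2$. Extending $\ug$ by $h_t\eg_2$ above the beam gives an $H^1$ field on a fixed rectangle. Therefore
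\begin{equation}\label{uest}
\|\ug/h\|+\|\ug\|_{L^4}+\|\ug\|_{L^2(\Gamma_o)}+\|h_t\|_{L^\infty}+|q|_\delta\lesssim D^{1/2}.
\end{equation}
Let $\psi=Y\chi(y/h)$ be the stream function of $\vg_Y$. Since $h_x^2\lesssim h$,
\begin{gather*}
|\vg_Y|\lesssim\frac{|Y|}h+|Y'|,\qquad
|\psi_{yy}|+|\psi_{xy}|\lesssim\frac{|Y|}{h^2}+\frac{|Y'|}h,\qquad
|\psi_{xx}|\lesssim|Y''|+\frac{|Y'|}{h^{1/2}}+\frac{|Y|(1+|h_{xx}|)}h,\\
|\partial_t\vg_Y-\vg_{Y_t}|\lesssim\frac{|Y||h_t|}{h^2}+\frac{|Y'||h_t|+|Y||h_{tx}|}{h}.
\end{gather*}
By \eqref{geom}, $\int Y^2h_{xx}^2/h\lesssim\int Y^2/h+\|Y\|_{L^\infty}^2$. Also $\int Y^2/h\lesssim\delta^{-1}Y(s)^2+\|Y'\|^2_{L^\infty}$. Integrating over $\Omega_h$, we obtain
\begin{equation}\label{vest}
\begin{gathered}
\|\nabla\vg_Y\|\lesssim|Y|_\delta,\qquad \|\vg_Y\|+\|\psi_{xx}\|\lesssim\|Y\|_{H^2}+\delta^{-1/2}|Y(s)|,\\
\|h\vg_Y\|\lesssim\|Y\|_{H^1},\qquad \|h(\partial_t\vg_Y-\vg_{Y_t})\|\lesssim D^{1/2}\|Y\|_{H^1}.
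\end{gathered}
\end{equation}
Define $I(Y)=\int_{\Omega_h}\ug\cdot\vg_Y-\int_0^Lh_tY'$. By \eqref{uest} and \eqref{vest}, $|I(Y)|\lesssim D^{1/2}\|Y\|_{H^1}$.

\begin{lemma}\label{lem:rey}
Let $Y$ be of class $C^1$ in time, with $Y(0)=0$ and $Y'\in E_N$. Then
\begin{equation}\label{rey}
\frac d{dt}I(Y)-I(Y_t)+12\nu\int_0^L\frac{qY}{h^3}-PY(s)-\delta^2\pa\zeta{Y'}=\operatorname{rem}(Y),
\end{equation}
where
\[
|\operatorname{rem}(Y)|\lesssim D\,|Y|_\delta+D^{1/2}\big(\|Y\|_{H^2}+\delta^{-1/2}|Y(s)|\big).
\]
\end{lemma}

\begin{proof}
Take $\Phi=Y\chi$ in \eqref{weak}. By \eqref{seal}, the last two terms equal $-PY(s)-\delta^2\pa\zeta{Y'}$. Next,
\[
\int(\ug_t+\ug\cdot\nabla\ug)\cdot\vg_Y=\frac d{dt}\int\ug\cdot\vg_Y-\int\ug\cdot(\partial_t\vg_Y+\ug\cdot\nabla\vg_Y)+\int_{\Gamma_o}u_1\,\ug\cdot\vg_Y .
\]
By \eqref{uest} and \eqref{vest}, all the inertial terms together equal $\frac d{dt}I(Y)-I(Y_t)+O(D|Y|_\delta)$. The damping term is $O(D^{1/2}\|Y''\|)$. Finally,
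\[
\int\nabla\ug:\nabla\vg_Y=\int\big(\partial_yu_1\,\psi_{yy}+2\partial_xu_1\,\psi_{xy}-\partial_xu_2\,\psi_{xx}\big).
\]
The function $u_1$ vanishes on the beam and on $\Gamma_b$, and $\chi'''=-12$. So the first term on the right is exactly $12\int qY/h^3$. Since $\psi_{xy}=0$ at $x=0$ and $x=L$, two integrations by parts turn the second term into $2\int\partial_yu_1\,\psi_{xx}$. The last two terms are thus $O(D^{1/2}\|\psi_{xx}\|)$, and \eqref{vest} concludes the proof.
\end{proof}

\subsection{Energy estimate}\label{sec:en}
The dissipation controls the flux well on average over a length $\delta$, but not pointwise. We therefore smooth the pressure jump. Let $\langle Y\rangle$ be the mean of $Y$ on $(s-\delta,s+\delta)$, and define $S^\delta\in1+E_N$ by
\begin{equation}\label{Sd}
\pa{S^\delta-1}{Y'}=G\,Y(L)+P\langle Y\rangle\qquad\text{whenever }Y(0)=0,\ Y'\in E_N .
\end{equation}
For $N\ge N(\delta)$,
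\begin{equation}\label{Sdest}
\|S^\delta-S\|_{H^2}+\|\partial_\tau(S^\delta-S)\|_{L^\infty}\lesssim\delta^2,\qquad \|S^\delta_\tau\|_{H^2}+\|S^\delta_{\tau\tau}\|_{H^2}\lesssim1 .
\end{equation}
To see this, first replace $E_N$ by $H^2_0$. Then $\pa{S^\delta-S}{Y'}=P(\langle Y\rangle-Y(s))=O(\delta^2\|Y''\|_{L^\infty})$, which gives the first bound. For the second, take for $Y'$ the Green function of $A$, which is bounded in $W^{3,\infty}$, and differentiate in $s$. The other two follow from $\partial_s^j\langle Y\rangle=\langle Y^{(j)}\rangle$. For fixed $\delta$, the error made by applying $\Pi_N$ tends to zero in $C^1([0,\tau_*];H^2)$.

We also fix $N_0$ and $f_1,f_2\in E_{N_0}$, depending smoothly on $s\in J$, such that $\int_0^sf_1=f_2(s)=1$ and $f_1(s)=\int_0^sf_2=0$.

\begin{lemma}\label{lem:en}
On $[0,\tau_\delta]$, for some $c>0$,
\[
\cN(\tau)\lesssim1+e^{-c\tau/\delta^2}\cN(0),\qquad \int_0^{\tau_\delta}D\,d\tau\lesssim\delta^5+\delta^7\cN(0)^2 .
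\]
\end{lemma}

\begin{proof}
We use \eqref{energy} with $S^\circ=S^\delta$. Since $|S_\tau|\lesssim|x-s|$, \eqref{data} and \eqref{Sdest} give
\[
|\bar Y|\lesssim\delta^3d^2,\qquad |\bar Y'|\lesssim\delta^3d,\qquad \|\bar Y''\|\lesssim\delta^3,\qquad \|\bar Y_t\|_{H^1}\lesssim\delta^5 .
\]
Hence $|\bar Y|_\delta\lesssim\delta^{5/2}$ and $\|\vg_{\bar Y}\|\lesssim\delta^3$. It follows that $1+\delta^{-4}\cE\asymp1+\cN^2$, and that \eqref{uest} holds for $(\wg,g_t,q-\bar Y)$ with $D^{1/2}+\delta^{5/2}$ on the right. By \eqref{Sd}, the first two terms on the right of \eqref{energy} add up to
\[
P\langle q-\bar Y\rangle\lesssim\delta^{5/2}|q-\bar Y|_\delta\lesssim\delta^{5/2}\big(D^{1/2}+\delta^{5/2}\big).
\]
By \eqref{vest}, the other terms on the right are $O\big((\delta^5+\delta^{5/2}D^{1/2})(D^{1/2}+\delta^{5/2})\big)$. For small $\delta$ we conclude that
\begin{equation}\label{e1}
\frac{d\cE}{dt}+\frac12D\le C\delta^5 .
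\end{equation}
Integration gives the bound on $\int D\,d\tau$.

To obtain decay of the elastic energy, apply \eqref{rey} with
\[
Y(0)=0,\qquad Y'=g-\Big(\int_0^sg\Big)f_1-g(s)f_2 .
\]
Then $Y(s)=Y'(s)=0$. Both coefficients are $O(\delta^2)$, because $\xg\in\mathcal K$. Using \eqref{order}, \eqref{uest} and \eqref{Sdest}, we get
\[
\delta^2\pa\zeta{Y'}\ge\tfrac12\|g\|_A^2-C\delta^4,\qquad |Y|_\delta\lesssim\delta^{-1/2}(\|g\|_A+\delta^2),\qquad \|Y_t\|_{H^1}\lesssim D^{1/2}+\delta^3 .
\]
Also $|\int qY/h^3|\lesssim D^{1/2}|Y|_\delta$ and $\|g\|_A\lesssim1$. Young's inequality in \eqref{rey} then yields
\begin{equation}\label{e2}
-\frac d{dt}I(Y)+\frac14\|g\|_A^2\le C(\delta^{-1}D+\delta^4).
\end{equation}
By \eqref{vest}, $|I(Y)|\lesssim\cE+\delta^4$. Moreover $\|\wg\|^2+\|g_t\|^2\lesssim D+\delta^5$. Add $\eps_0\delta$ times \eqref{e2} to \eqref{e1}, with $\eps_0$ small and fixed. For $\widetilde\cE=\cE-\eps_0\delta I(Y)$ we obtain
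\[
\frac{d\widetilde\cE}{dt}+c\delta\widetilde\cE\le C\delta^5 .
\]
Hence $\cE(t)\lesssim\delta^4+e^{-c\delta t}\cE(0)$. Since $\delta t=\tau/\delta^2$, this is the first estimate.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{th:red}]
By Lemma \ref{lem:en}, $\cN$ stays bounded on $[0,\tau_\delta]$, so the second condition in \eqref{boot} is never saturated for small $\delta$. It remains to show that
\begin{equation}\label{goal}
\sup_{\tau\le\tau_\delta}|\xg(\tau)-\cR^\tau\xg(0)|\to0
\end{equation}
along any sequence of such solutions with $\delta\to0$ and $N\ge N(\delta)$. This also forces $\tau_\delta=\tau_*$ for small $\delta$. Constants may now depend on $M$. We constantly use $\int D\,d\tau\lesssim\delta^5$ and $\int D^{1/2}d\tau\lesssim\delta^{5/2}$. We write $f_\delta\approx f_\delta'$ if $\int_0^\tau(f_\delta-f_\delta')\to0$ uniformly on $[0,\tau_\delta]$.

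We need two test functions. The first, $Y_0$, is smooth and independent of time, vanishes near $0$, and equals $1$ near $[\min J,L]$. The second is $Y_1=\int_0^x\phi$. Both belong to $C([0,\tau_*];H^3)\cap C^1([0,\tau_*];H^1)$. We increase $N(\delta)$ so that $\int_0^x\Pi_NY_i'$ is within $\delta^{10}$ of $Y_i$ in this space. Then \eqref{rey} holds for $Y_i$ with an additional error $O(\delta^7(1+D))$, provided $I$ is evaluated on the projected function. This error plays no role below. Put
\[
\Lambda=12\nu\int_0^L\frac q{h^3},\qquad \mu=\frac{12\nu}{\delta^2}\int_0^L\frac{q\,(x-s)^2}{h^3},\qquad \Xi=\delta\int_0^L\Big(h+\frac1h\Big).
\]

\emph{Step 1: the pressure drop.} We have $|\int q(1-Y_0)/h^3|\lesssim D^{1/2}$. So \eqref{rey} for $Y_0$ gives
\begin{equation}\label{drop}
\Lambda=P-\frac d{dt}I(Y_0)+o(1)\ \text{ in }L^1(d\tau),\qquad |I(Y_0)|\lesssim\min(D^{1/2},\delta^{3/2}).
\end{equation}
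In particular $\Lambda\approx P$. Let $\bar\sigma=\langle\zeta_x\rangle=(\zeta(s+\delta)-\zeta(s-\delta))/(2\delta)$. Then $\bar\sigma$ is bounded and $|\zeta_x-\bar\sigma|\lesssim d^{1/2}$. Since $\delta^2\zeta_t=h_t-\delta^3S_\tau$, we have $|d\bar\sigma/dt|\lesssim\delta^{-3}D^{1/2}+1$. Thus $I(Y_0)\,d\bar\sigma/dt=O(\delta^{-3}D+D^{1/2})$ tends to zero in $L^1(d\tau)$. Multiplying \eqref{drop} by $\bar\sigma$ and integrating by parts in time gives $\bar\sigma\Lambda\approx P\zeta_x(s)$. Furthermore
\[
\Big|\int\frac{q(\zeta_x-\bar\sigma)}{h^3}\Big|\lesssim D^{1/2}\Big(\int d^{-5}\Big)^{1/2}\lesssim\delta^{-2}D^{1/2}.
\]
Therefore
\begin{equation}\label{slope}
12\nu\int_0^L\frac{q\zeta_x}{h^3}\approx P\zeta_x(s).
\end{equation}

\emph{Step 2: the force balance at the gap.} Apply \eqref{rey} to $Y_1$, which vanishes at $s$, and divide by $\delta^2$. The first term is $\delta\frac d{d\tau}I(Y_1)\approx0$, and the second is $O(\delta D^{1/2})$. By \eqref{order}, the remainder is $O(\delta^{-7/2}D+\delta^{-2}D^{1/2})$, which tends to zero in $L^1(d\tau)$. Using \eqref{phi}, we get
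\begin{equation}\label{bal}
\frac{12\nu}{\delta^2}\int_0^L\frac{qY_1}{h^3}\approx-P\zeta_x(s)-B_1V+B_2m .
\end{equation}
By the definition of $B_3$,
\[
Y_1=S_x+B_3(x-s)^2+O(|x-s|^3)=h_x-\delta^2\zeta_x+B_3(x-s)^2+O(|x-s|^3).
\]
The last term contributes $O(\delta^{-2}D^{1/2})$ to \eqref{bal}. Since $q_x=-h_t$ and $h=1$ at both ends,
\[
\int_0^L\frac{qh_x}{h^3}=\frac12\frac d{dt}\int_0^L\Big(h+\frac1h\Big).
\]
By \eqref{slope}, the terms $P\zeta_x(s)$ cancel, and \eqref{bal} becomes
\begin{equation}\label{Xi}
6\nu\dot\Xi\approx-B_1V+B_2m-B_3\mu .
\end{equation}

\emph{Step 3: compactness.} Set $x=s+\delta X$, $\hat q=\delta^{-5}q$ and $\hat h=m+\kappa X^2/2$. Then $\delta^{-2}h\asymp1+X^2$, and $\delta^{-2}h-\hat h\to0$ locally uniformly in $X$, uniformly in $\tau$. Hence
\[
\Xi=\pi\sqrt{2/(\kappa m)}+o(1)=\xi/\varrho+o(1)
\]
uniformly. Extended by zero, $\hat q$ is bounded in $L^2\big((1+X^2)^{-3}dX\,d\tau\big)$, by \eqref{uest}. So $\mu$ is bounded in $L^2(d\tau)$, and \eqref{Xi} shows that $\xi$ is equicontinuous up to an error $o(1)$.

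Let $U(X,\tau)=\int_0^{s+\delta X}\zeta\,dx$. Differentiating $S_x(s(\tau),\tau)=0$ gives $S_\tau=-\kappa\dot s(x-s)+O((x-s)^2)$. From $q=F-\int_0^xh_t$ and \eqref{data} we deduce, for bounded $X$,
\begin{equation}\label{qhat}
\hat q=Q_\delta-\partial_\tau U+\dot s\,\hat h+o(1),\qquad U=V+o(1),
\end{equation}
with uniform errors. The function $\int_0^1U\,dX$ is therefore bounded in $H^1(d\tau)$, and $V$ is also equicontinuous up to $o(1)$.

Extend $\xg$ by its last value after $\tau_\delta$. Along a subsequence, $\tau_\delta\to\tau_\infty$, $\xg$ converges uniformly, and $\hat q$ converges weakly in the weighted space. We keep the same letters for the limits.

\emph{Step 4: identification.} By \eqref{qhat}, $\hat q=Q-\dot V+\dot s\,\hat h$ on $\R\times(0,\tau_\infty)$. The functions $1$ and $X^2$ are square integrable for the weight $(1+X^2)^{-3}$. Dominated convergence then identifies the weak limits of $\Lambda$ and $\mu$:
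\[
P=12\nu\int_\R\frac{\hat q}{\hat h^3}\,dX,\qquad \mu=12\nu\int_\R\frac{\hat qX^2}{\hat h^3}\,dX .
\]
With $\ell=\sqrt{2m/\kappa}$ we have $\Xi=\pi\ell/m$ and
\[
\int\frac1{\hat h^{2}}=\frac{\pi\ell}{2m^2},\qquad \int\frac1{\hat h^{3}}=\frac{3\pi\ell}{8m^3},\qquad \int\frac{X^2}{\hat h^{2}}=\frac{\pi\ell^3}{2m^2},\qquad \int\frac{X^2}{\hat h^{3}}=\frac{\pi\ell^3}{8m^3}.
\]
It follows that
\[
Q-\dot V=\frac{P\sqrt{2\kappa}}{9\pi\nu}m^{5/2}-\frac43\dot s\,m,\qquad \mu=\frac{2Pm}{3\kappa}+\frac{8\nu}{\kappa}\dot s\,\Xi .
\]
Since $m=r^2\xi^{-2}$, the first identity is the first equation of \eqref{ode}. Insert the second in \eqref{Xi}. The factor $\varrho$ in $\xi=\varrho\,\Xi$ removes the term in $\dot s\,\Xi$, and we obtain the second equation of \eqref{ode}. Uniqueness for \eqref{ode} gives \eqref{goal}.
\end{proof}

\section{Nonlinear system}\label{sec:per}

\subsection{The period map}\label{sec:map}
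The controls used below start with $s=s_0$ and $\dot s=0$, and produce $T$-periodic data. Consider the Galerkin state $(h,h_t,\Theta)$ at a multiple of $T$, and write
\[
\delta^{-2}(h-S^\delta)=\zeta^\perp+c_1f_1+c_2f_2,\qquad \zeta^\perp\in E_N,\qquad \int_0^{s_0}\zeta^\perp=\zeta^\perp(s_0)=0 .
\]
By \eqref{Sdest}, $(c_1,c_2)$ differs from $(V,m)$ by a fixed, uniformly bounded vector. So the state has coordinates $(\xg,Z)$, where $Z=(\zeta^\perp,h_t,\Theta)$ ranges over a finite-dimensional vector space. The function $\Psi^0=\Psi-F(0)\chi$ is linear in $Z$, and we use the norm
\[
\|Z\|=\|\zeta^\perp\|_{H^2}+\delta^{-2}\|h_t\|+\delta^{-2}\Big(\int_\Omega d^{-2}(\Psi^0_z)^2+d^2(\Psi^0_x)^2\Big)^{1/2}.
\]
Under \eqref{geom}, $\|\ug\|^2\asymp\int_\Omega(d^{-2}\Psi_z^2+d^2\Psi_x^2)$. Also $F(0)=O(\delta^5)$. Hence $1+\|Z\|\asymp1+\cN$ when $\xg\in\mathcal K$, either quantity is bounded independently of $\delta$, and $\delta$ is small.

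Theorem \ref{th:red} now has the following consequence. We can fix $M$ so that, for small $\delta$ and $N\ge N(\delta)$,
\begin{equation}\label{tail}
\xg(0)\in K,\ \|Z(0)\|\le M\quad\Longrightarrow\quad \|Z(jT)\|\le M/2\ \text{ whenever }\ \tau_*/4\le j\delta^3T\le\tau_* .
\end{equation}
We denote by $\mathcal F$ the time-$T$ map of the Galerkin system in the coordinates $(\xg,Z)$. It is continuous on its open domain.

\subsection{A second periodic solution}
We use the congruence for the fixed point index $\operatorname{ind}$ due to Zabreiko--Krasnosel'skii and Steinlein \cite{ZK,St}; see also \cite{Do}. Let $\mathcal O$ be open in a finite-dimensional space, let $\mathcal F$ be continuous on $\mathcal O$ with values in that space, and let $l$ be prime. Let $\mathcal O_l$ be the set of points of $\mathcal O$ whose first $l-1$ iterates lie in $\mathcal O$. If the fixed points of $\mathcal F^l$ in $\mathcal O_l$ form a compact set, then
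\[
\operatorname{ind}(\mathcal F^l,\mathcal O_l)\equiv\operatorname{ind}(\mathcal F,\mathcal O)\pmod l .
\]

\begin{proof}[Proof of Theorem \ref{th:two}]
Take $s\equiv s_0$, $\delta=\eps^{1/5}$ and $Q_\delta=\widetilde Q$. Then \eqref{data} gives $F=\eps\widetilde Q$ and $G=0$. Since $Q<0$ and $a_1<0$, the autonomous system \eqref{ode} has an equilibrium $\xg_*$, with $\xi_*^5=a_1/Q$. Its Jacobian matrix has determinant $5a_1a_3\xi_*^{-6}\ne0$. We can therefore fix a small $\tau_0>0$ and a small closed disc $K$ centred at $\xg_*$ such that $\cR^\tau$ is defined on $K$ for $\tau\le\tau_*:=4\tau_0$, and
\[
|\cR^\tau\xg-\xg|\ge c|\xg-\xg_*|\qquad\text{for }\xg\in K,\ \tau\in[\tau_0,2\tau_0].
\]
For these $\tau$, the index of $\cR^\tau$ on $K$ is $\pm1$.

Let $\mathcal O$ be the interior of $K\times\{\|Z\|\le M\}$. For small $\delta$, Bertrand's postulate gives a prime $l$ with $\tau_l:=l\delta^3T\in[\tau_0,2\tau_0]$. By Theorem \ref{th:red} and \eqref{tail}, the linear homotopy from $\mathcal F^l$ to $(\xg,Z)\mapsto(\cR^{\tau_l}\xg,0)$ has no fixed point on $\partial\mathcal O$. So $\operatorname{ind}(\mathcal F^l,\mathcal O)=\pm1$.

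A fixed point of $\mathcal F^l$ in $\overline{\mathcal O}$ satisfies $\xg=\xg_*+o(1)$ as $\delta\to0$. By Theorem \ref{th:red}, the same holds along its whole periodic trajectory. Its iterates $\mathcal F^j=\mathcal F^{l+j}$, $0\le j<l$, satisfy $\|Z\|\le M/2$ by \eqref{tail}. These fixed points thus form a compact subset of $\mathcal O_l$. By excision and the congruence above, $\operatorname{ind}(\mathcal F,\mathcal O)\ne0$.

For each $N\geq N(\delta)$ we have found a $T$-periodic Galerkin solution with
\[
\min_xh=\delta^2(m_*+o(1)),\qquad m_*=\Big(\frac{9\pi\nu\,Q}{P\sqrt{2\kappa}}\Big)^{2/5}.
\]
For fixed $\delta$, Theorem \ref{th:red} gives the bounds \eqref{bound2} of the appendix, uniformly in $N$. Theorem \ref{th:comp} yields a $T$-periodic regular solution with the same estimate on $\min h$. This proves the theorem with $C_*=9\pi\nu/(|P|\sqrt{2\kappa})$, evaluated at $s_0$.
\end{proof}

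\subsection{Chaotic solutions}\label{sec:chaos}
Let $J'\subset J$ be an arbitrarily small interval with $s_0$ in its interior. A \emph{pulse from $s'$ to $s''$} is a control, of any duration, such that $s$ takes values in $J'$, $(s,Q)=(s',0)$ near the initial time, and $(s,Q)=(s'',0)$ near the final time. Consider a continuous map from an open subset of $\mathcal P$ into $\mathcal P$. We call it \emph{attainable from $s'$ to $s''$} if, on each compact subset of its domain, it is a uniform limit of final-time maps $\cR^{\tau_*}$ of such pulses. Attainable maps are stable under composition, when the endpoints match, and under locally uniform limits.

\begin{lemma}\label{lem:att}
Let $f:(0,\infty)\to\R$ be continuous and let $\xi^-=\xi+a_3(s_0)V$. In the coordinates $(\xi^-,\xi)$, the map
\begin{equation}\label{henon}
(\xi^-,\xi)\longmapsto\big(\xi,\ f(\xi)-\xi^-\big)
\end{equation}
is attainable from $s_0$ to $s_0$ on the set where $f(\xi)>\xi^-$.
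\end{lemma}

\begin{proof}
The maps below are obtained as limits by continuous dependence for ordinary differential equations.

(a) A short, large pulse of $Q$ with $s$ constant gives $(V,\xi)\mapsto(V+v,\xi)$, for any $v\in\R$.

(b) A fast passage of $s$ from $s'$ to $s''$ with $Q=0$ gives $(V,\xi)\mapsto(V+\xi^{-2}\int_{s'}^{s''}a_2,\ \xi)$.

(c) Keep $s$ constant. Apply (a) with $v=-\lambda/(\eps a_3)$, wait for a time $\eps$, and apply (a) with $-v$. While waiting, $\dot\xi=\lambda/\eps+O(1)$ and $\dot V=O(1)$. As $\eps\to0$ we get $(V,\xi)\mapsto(V,\xi+\lambda)$ on $\{\xi+\lambda>0\}$, for any $\lambda\in\R$.

(d) Apply (c) with a large $\lambda$, wait for a time $1$, and apply (c) with $-\lambda$. While waiting, the nonlinear terms of \eqref{ode} are $O(\lambda^{-2})$. As $\lambda\to\infty$ we get $(V,\xi)\mapsto(V,\xi-a_3V)$ on $\{\xi>a_3V\}$.

(e) Go from $s_0$ to $s_1$ by (b), conjugated by the shift (c) of size $\lambda\ge0$. Return by (b), conjugated by a shift whose size tends to infinity. This gives $(V,\xi)\mapsto(V+C(\xi+\lambda)^{-2},\xi)$, where $C=\int_{s_0}^{s_1}a_2$ is any small number of either sign. By composition we may add to $V$ any linear combination of the functions $(\xi+\lambda)^{-2}$, $\lambda\ge0$. These combinations are dense in the continuous functions on any compact interval of $(0,\infty)$. Indeed, a measure that annihilates them annihilates every $\xi^{-j}$ with $j\geq2$, by differentiation in $\lambda$, and so vanishes by the Weierstrass theorem. Hence $(V,\xi)\mapsto(V+g(\xi),\xi)$ is attainable for every continuous $g$.

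The map (e) followed by (d) is \eqref{henon}, with $f(\xi)=2\xi-a_3(s_0)g(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chaos}]
Since $G_*(s_0)=0$, we can choose $J'$ so that $|G_*|\le R/2$ on $J'$. Let $b=8n+12$, and put
\[
J_0=[b,\,b+n+1],\qquad J_i=[b+i-\tfrac14,\ b+i+\tfrac14]\quad(1\le i\le n).
\]
Choose a continuous $f$ with $f(\xi)=2b+b(\xi-b-i)$ on $J_i$ for $1\le i\le n$. In the coordinates $(\xi^-,\xi)$ let $K=J_0\times\bigcup_{i\geq1}J_i$. On $K$ we have $f(\xi)-\xi^-\ge\frac34b-n-1>0$. By Lemma \ref{lem:att} there is a pulse from $s_0$ to $s_0$, of duration $\tau_*$, whose final-time map is within $1/4$ of \eqref{henon} on $K$.

Extend this pulse periodically. Given a large $T$, set $\delta=(\tau_*/T)^{1/3}$ and define $F,G$ by \eqref{data} with $Q_\delta(t)=Q(\delta^3t)$. These data are smooth and $T$-periodic, and $\|F\|_{C^k}+\|G\|_{C^k}\le R/2+O(\delta^3)\le R$.

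Write $\mathcal F=(\mathcal F^-,\mathcal F^0,\mathcal F^Z)$ in the coordinates $(\xi^-,\xi,Z)$. By Theorem \ref{th:red} and \eqref{tail}, for large $T$ and $N\geq N(\delta)$ we have, on $K\times\{\|Z\|\le M\}$,
\[
|\mathcal F^--\xi|\le\tfrac12,\qquad |\mathcal F^0-f(\xi)+\xi^-|\le\tfrac12,\qquad \|\mathcal F^Z\|\le M .
\]
Let $(i_j)$ be $l$-periodic. Consider the compact convex set of families
\[
\omega_j=(\xi_j^-,\xi_j,Z_j)\in J_0\times J_{i_j}\times\{\|Z\|\le M\},\qquad j\in\mathbb Z/l\mathbb Z .
\]
Map such a family to the family $(\tilde\omega_j)$ given by
\[
\tilde\xi_j^-=\mathcal F^-(\omega_{j-1}),\qquad \tilde\xi_j=\xi_j+\frac{\xi_{j+1}-\mathcal F^0(\omega_j)}b,\qquad \tilde Z_j=\mathcal F^Z(\omega_{j-1}).
\]
Then $\tilde\xi_j^-\in J_0$ and $\|\tilde Z_j\|\le M$. By the choice of $f$,
\[
|\tilde\xi_j-b-i_j|\le\frac{|\xi_{j+1}-b|+|\xi_j^--b|+\frac12}{b}\le\frac{2n+3}{b}=\frac14 .
\]
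So the set is mapped continuously into itself. Brouwer's theorem gives a fixed point, and at a fixed point $\mathcal F(\omega_j)=\omega_{j+1}$ for all $j$. This is an $lT$-periodic Galerkin solution with $\xi(jT)\in J_{i_j}$.

We have $\min_xh=\delta^2(r(s_0)^2\xi^{-2}+O(\delta^{1/2}))$ at the times $jT$. Hence, for small $\delta$, there are disjoint compact intervals $I_i\subset(0,\infty)$, independent of $N$ and of the sequence, such that $\min_xh(\cdot,jT)\in I_{i_j}$.

Now fix $\delta$. Theorem \ref{th:red}, applied on each period, gives the bounds \eqref{bound2} uniformly in $N$ and in the sequence. For a periodic sequence, let $N\to\infty$ by Theorem \ref{th:comp}. For an arbitrary sequence, do the same using, at level $N$, a periodic sequence that agrees with it for $|j|\le N$.

Finally, consider all regular solutions that satisfy these bounds and have $\min_xh(\cdot,jT)\in\bigcup I_i$ for every $j$. By Theorem \ref{th:comp} they form a compact set, which is invariant under translation by $T$. The itinerary maps it continuously onto $\{1,\dots,n\}^{\mathbb Z}$ and intertwines the translation with the shift. The topological entropy is therefore at least $\log n$.
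\end{proof}

\appendix
\section{Solutions that stay away from the bottom}

In this appendix $F,G\in C_b^\infty(\R)$. We consider solutions on $\R$ such that, for all $t$,
\begin{equation}\label{bound2}
h\ge1/M,\qquad \|h\|_{H^2}+\|h_t\|+\|\ug\|\le M,\qquad \int_t^{t+1}D\le M .
\end{equation}
Constants may depend on $M$, but not on $N$. For $\Psi=Y\chi+\Theta\in\cV$ put
\[
|\Psi|_0=\|\Psi\|_{H^1}+\|Y\|_{H^1},\qquad |\Psi|_1=\|\Psi\|_{H^2}+\|Y\|_{H^2},\qquad |\Psi|_{1/2}=|\Psi|_0^{1/2}|\Psi|_1^{1/2}.
\]
The last quantity controls $\|\nabla\Psi\|_{L^4}$ and $\|\cT\Psi\|_{L^\infty}$. Since $\ug_t=\ug_h[\Psi_t-z\Psi_z\cT\Psi/h]$, equation \eqref{weak} reads
\begin{equation}\label{abs}
\cM_h(\Psi_t,\Phi)+\cD_h(\Psi,\Phi)+\cB_h(\Psi,\Psi,\Phi)+\pa{h-1}{\cT\Phi}=-G\,\Phi(L,1),\qquad h_t=\cT\Psi .
\end{equation}
Here, with $\ug^i=\ug_h[\Psi^i]$,
\begin{align*}
\cM_h(\Psi^1,\Psi^2)&=\int\ug^1\cdot\ug^2+\int\cT\Psi^1\,\cT\Psi^2,\\
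\cD_h(\Psi^1,\Psi^2)&=\nu\int\nabla\ug^1:\nabla\ug^2+\gamma\int(\cT\Psi^1)'(\cT\Psi^2)',\\
\cB_h(\Psi^1,\Psi^2,\Psi^3)&=\int\big(\ug^1\cdot\nabla\ug^2-\ug_h[z\Psi^2_z\cT\Psi^1/h]\big)\cdot\ug^3-\frac12\int_{\Gamma_o}(\ug^1\cdot\ug^2)u^3_1 .
\end{align*}
Pulled back to $\Omega$, the coefficients of these forms are polynomials in $z,h,1/h,h_x,h_{xx}$. The factor $h_{xx}$ is absent from $\cM_h$, and it enters only through products $h_{xx}\nabla\Psi^i$, at most once in each term of $\cB_h$. The boundary term is the integral over $\Omega$ of $\partial_x(x\Psi^1_z\Psi^2_z\Psi^3_z/L)$. By \eqref{prod} and H\"older's inequality, $\cM_h$ and $\cD_h$ are bounded and coercive for $|\cdot|_0$ and $|\cdot|_1$ respectively, and
\begin{equation}\label{tri}
|\cB_h(\Psi^1,\Psi^2,\Psi^3)|\lesssim\sum_{\rm cyclic}|\Psi^1|_1|\Psi^2|_{1/2}|\Psi^3|_{1/2},\qquad
|(\partial_t\cM_h)(\Psi^1,\Psi^2)|\lesssim|\Psi|_1|\Psi^1|_{1/2}|\Psi^2|_{1/2}.
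\end{equation}
The three forms are smooth functions of $h\in H^2$, and their derivatives in $h$ obey the same upper bounds as the forms themselves.

\subsection{Regularity in time}
Write $\Psi^{(k)}=\partial_t^k\Psi$, and set $\cE_k=|\Psi^{(k)}|_0^2+\|h^{(k)}\|_{H^2}^2$ and $D_k=|\Psi^{(k)}|_1^2$.

\begin{lemma}\label{lem:time}
For each $k$ there are $N_k$ and $C_k$, depending only on $M$ and on a bound for $\|F\|_{C^{k+1}}+\|G\|_{C^{k+1}}$, such that
\[
\sup_t\Big(\cE_k(t)+\int_t^{t+1}D_k\Big)\le C_k
\]
for every periodic Galerkin solution with $N\ge N_k$, and every regular solution, that satisfies \eqref{bound2}.
\end{lemma}

\begin{proof}
The case $k=0$ is \eqref{bound2}. Assume the result for $j<k$. Let $g=1+\sum_{j<k}D_j$, whose integral over unit intervals is bounded. The number $\mathsf K=1+\sup_t\cE_k$ is finite, and we must bound it. Put $\Phi_j=\Psi^{(j)}-F^{(j)}\chi$. This is an admissible test function, and $\cT\Phi_j=h^{(j+1)}$.

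Differentiating \eqref{abs} $k$ times gives
\[
\cM_h(\Psi^{(k+1)},\Phi)+\cD_h(\Psi^{(k)},\Phi)+\pa{h^{(k)}}{\cT\Phi}=R_k(\Phi).
\]
For $j<k$ we have $|\Psi^{(j)}|_{1/2}\lesssim g^{1/4}$ and $\|h^{(j)}\|_{H^2}\lesssim1$. Leibniz' rule and \eqref{tri} therefore yield
\begin{multline*}
|R_k(\Phi)|\lesssim(1+\cE_k)^{1/2}\big(g^{1/2}|\Phi|_1+g^{3/4}|\Phi|_{1/2}\big)+g^{1/2}|\Psi^{(k)}|_{1/2}|\Phi|_{1/2}\\
+g^{1/4}\big(|\Psi^{(k)}|_1|\Phi|_{1/2}+|\Psi^{(k)}|_{1/2}|\Phi|_1\big).
\end{multline*}
Taking $\Phi=\Phi_k$ and using Young's inequality, we get
\[
\frac d{dt}\Big(\cM_h(\Phi_k,\Phi_k)+\|h^{(k)}\|_A^2\Big)+cD_k\le Cg\,(1+\cE_k).
\]
Gronwall's lemma on unit intervals gives
\begin{equation}\label{ug}
\sup_t\int_t^{t+1}D_k\lesssim\mathsf K,\qquad \mathsf K\lesssim1+\sup_t\int_t^{t+1}\cE_k .
\end{equation}

To bound the last integral, we use the equation differentiated only $k-1$ times. It implies
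\begin{equation}\label{low}
\big|\cM_h(\Phi_k,\Phi)+\pa{\partial_t^{k-1}(h-1)}{\cT\Phi}\big|\lesssim g^{1/2}|\Phi|_1+g^{3/4}|\Phi|_{1/2}.
\end{equation}
Let $(\Phi^i)$ be a sequence in $\bigcup\cV_N$ whose span is dense in $\cV_0$. For each $\eps>0$ there are $i_\eps$ and $C_\eps$ such that
\[
|\Phi|_0\le\eps|\Phi|_1+C_\eps\sum_{i\le i_\eps}|\cM_h(\Phi,\Phi^i)|
\]
for all $\Phi\in\cV_0$ and all $h$ as in \eqref{bound2}. This follows by contradiction, since the unit ball of $|\cdot|_1$ is compact for $|\cdot|_0$, the admissible $h$ form a compact set in $C^1$, and $\cM_h$ is coercive. If $\cV_N$ contains these $\Phi^i$, then \eqref{low} gives $|\Phi_k|_0\le\eps|\Phi_k|_1+C_\eps g^{3/4}$. Multiply by $|\Phi_k|_0\lesssim\mathsf K^{1/2}$ and use \eqref{ug}. On any interval of length $3$,
\[
\int|\Phi_k|_0^2\le C\eps\mathsf K+C_\eps\mathsf K^{1/2}.
\]
Now take $\Phi=\partial_t(\theta\Phi_{k-1})$ in \eqref{low}, where $\theta\geq0$ is a cut-off in time supported in such an interval. Integrating the elastic term by parts in time gives
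\[
\int\theta\,\|h^{(k)}\|_A^2\lesssim\int|\Phi_k|_0^2+\mathsf K^{1/2}.
\]
By \eqref{ug}, $\mathsf K\le C\eps\mathsf K+C_\eps\mathsf K^{1/2}$. Choosing $\eps$ small bounds $\mathsf K$.
\end{proof}

\subsection{Compactness and regularity in space}
\begin{theorem}\label{th:comp}
Let $(h_N,\Psi_N)$, $N\to\infty$, be periodic Galerkin solutions satisfying \eqref{bound2}, with periods that may depend on $N$. Then a subsequence converges, in $C^1([0,L])\times H^1(\Omega)$ and locally uniformly in time, to a regular solution satisfying \eqref{bound2}. The same holds for a sequence of regular solutions satisfying \eqref{bound2}.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:time}, each time derivative of $(h_N,\Psi_N)$ is eventually bounded in $L^\infty(\R;H^2\times\cV)$. Along a subsequence, each of them converges locally uniformly in time, weakly in $H^2\times\cV$ and strongly for the norms of $C^1$ and $|\cdot|_0$. Taking $\Phi=Y\chi$ in \eqref{abs} gives $|\pa{h_N-1}{\varphi}|\lesssim\|\varphi\|_{H^1}$ for $\varphi\in E_N$. The choice $\varphi=h_N-1-\Pi_N(h-1)$ shows that $h_N\to h$ strongly in $H^2$ at each time. We can therefore pass to the limit in \eqref{abs}. The limit satisfies \eqref{weak}, with $\Psi\in C_b^\infty(\cV)$ and $Ah\in C^\infty_b(H^{-1})$. In particular $h\in C_b^\infty(H^3)$ and $\vg_q\in C_b^\infty(\boldsymbol H^2)$.

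The field $\wg=\ug-\vg_q$ and the pressure $\varpi=p+\frac12|\ug|^2-G$ solve weakly
\[
-\nu\Delta\wg+\nabla\varpi=\boldsymbol f:=-\ug_t-\ug\cdot\nabla\ug+\tfrac12\nabla|\ug|^2+\nu\Delta\vg_q,\qquad \operatorname{div}\wg=0,
\]
with $w_2=\varpi=0$ on $\Gamma_o$ and $\wg=0$ on the rest of the boundary. For this problem, $\boldsymbol f\in\boldsymbol L^2$ implies $(\wg,\varpi)\in\boldsymbol H^2\times H^1$. Indeed, as in \cite{Ca2}, reflect across $\Gamma_o$, with $w_1$ even and $w_2,\varpi$ odd. This gives a Dirichlet problem in a domain whose sides are $H^3$ graphs and which has four corners. Since $h_x=0$ at the ends, a dilated neighbourhood of each corner is an $H^3$-small perturbation of a corner of a square. In a square the $\boldsymbol H^2\times H^1$ estimate holds by \cite{KO}. Localization gives the claim, uniformly for $h\geq1/M$ bounded in $H^3$.

After pull-back to $\Omega$, the solution operator depends smoothly on $h\in H^3$, both from $(\boldsymbol H^1)'$ to $\boldsymbol H^1$ and from $\boldsymbol L^2$ to $\boldsymbol H^2$. By interpolation it also does so from $\boldsymbol L^{8/5}$ to $\boldsymbol H^{7/4}\subset\boldsymbol L^\infty$. Since $\boldsymbol f\in C_b^\infty(\boldsymbol L^{8/5})$, we get $\ug\in C_b^\infty(\boldsymbol L^\infty)$. Then $\boldsymbol f\in C_b^\infty(\boldsymbol L^2)$, and $(\ug,p)\in C_b^\infty(\boldsymbol H^2\times H^1)$. Integrating by parts in \eqref{weak} now gives the beam equation with a right-hand side in $C_b^\infty(L^2)$. Hence $h\in C_b^\infty(H^4)$.

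For regular solutions the proof is the same, with $\Pi_N$ replaced by the identity.
\end{proof}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem \ref{th:uniq}]
Consider a regular solution satisfying \eqref{bound}, and let $R\le1$. Here $D\asymp|\Psi|_1^2$. Identity \eqref{energy} with $S^\circ=1$ gives $d\cE/dt+\frac12D\le CR^2$ if $R$ is small. Testing \eqref{abs} with $\Phi=-\chi\int_0^x(h-1)$ and using \eqref{tri} gives
\[
\frac d{dt}\cM_h(\Psi,\Phi)+\frac12\|h-1\|_A^2\le C(D+R^2).
\]
Add a small multiple of the second inequality to the first. Since $\cE$ is bounded on $\R$, we obtain $\cE(t)+\int_t^{t+1}D\lesssim R^2$ for all $t$. By Lemma \ref{lem:time}, $\Psi$ is bounded in $H^2(t,t+1;\cV)$. Interpolation in time then gives $|\Psi|_1+|\Psi_t|_1\lesssim R^{1/4}$.

Let $(\tilde h,\tilde\Psi)$ be the difference of two such solutions, and let $h$ be the height of the first. Then $\tilde\Psi\in\cV_0$, $\tilde h_t=\cT\tilde\Psi$, and
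\[
\cM_h(\tilde\Psi_t,\Phi)+\cD_h(\tilde\Psi,\Phi)+\pa{\tilde h}{\cT\Phi}=O\big(R^{1/4}(|\tilde\Psi|_1+\|\tilde h\|_A)\,|\Phi|_1\big).
\]
Test with $\Phi=\tilde\Psi-\eps_0\chi\int_0^x\tilde h$, where $\eps_0$ is small and fixed. For small $R$, the quantity
\[
\tilde\cE=\tfrac12\cM_h(\tilde\Psi,\tilde\Psi)+\tfrac12\|\tilde h\|_A^2-\eps_0\cM_h\Big(\tilde\Psi,\ \chi\int_0^x\tilde h\Big)\asymp|\tilde\Psi|_0^2+\|\tilde h\|_A^2
\]
satisfies $d\tilde\cE/dt+c\tilde\cE\le0$. It is bounded on $\R$, so it vanishes identically.
\end{proof}

\end{document}
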